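# Sharp Volume Thresholds for Collapsed Manifolds With Ricci Curvature Bounded Below

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Kong, Rong and Xu proved that an $n$-manifold with $\operatorname{Ric}\ge-(n-1)$, whose universal cover has a unit ball of volume at least $v$, is an infra-nilmanifold if its diameter is below some $\epsilon(n,v)$. We determine the best $\epsilon(n,v)$ as $v\to0$, up to a dimensional factor: it is $v^{1/2}$ for $n\le5$ and $v^{(n-3)/(n-1)}$ for $n\ge5$. We also find the sharp volume bound for each rank of the fundamental group, and prove the nilpotent fibration theorem with a threshold linear in $v$.

## 0. Introduction

A closed manifold is maximally collapsed if its diameter is small compared with a bound on its curvature. When $|\sec|\le1$, such a manifold is an infra-nilmanifold ([Gr1], [Ru]), a fact that underlies the nilpotent structures of Cheeger–Fukaya–Gromov [CFG].

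With only a lower bound on Ricci curvature, a small round sphere shows that a further hypothesis is needed. Huang–Kong–Rong–Xu [HKRX] found one in the Riemannian universal cover $\tilde M$. They proved that $M$ is an infra-nilmanifold if
$$\operatorname{Ric}_M\ge-(n-1),\qquad \operatorname{vol}B(\tilde p,1)\ge v>0,\qquad \operatorname{diam}(M)<\epsilon(n,v),$$
and they proved a corresponding fibration theorem. Huang [Hu] and Rong [Ro] later replaced $\tilde M$ by local covers, and Rong gave a proof without Ricci flow. There are versions for RCD spaces ([ZZ], [Wa1]), and Wang [Wa2] has constructed singular fibrations under a local Reifenberg condition. In these works the non-collapsing constant is fixed, and no rate for $\epsilon(n,v)$ is obtained.

Here we allow the covering space to collapse, and find how fast it may do so. Throughout, $n\ge2$ and
$$\alpha(n)=\tfrac12\quad(n\le5),\qquad \alpha(n)=\tfrac{n-3}{n-1}\quad(n\ge5).$$

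**Theorem A** (Maximally collapsed manifolds, optimal threshold). *There are $c(n),C(n)>0$ such that a complete $n$-manifold $M$ with*
$$\operatorname{Ric}_M\ge-(n-1),\qquad \operatorname{vol}B(\tilde p,1)\ge v>0,\qquad \operatorname{diam}(M)<c(n)\,v^{\alpha(n)}$$
*is diffeomorphic to an infra-nilmanifold $G/\Gamma$ with $[\Gamma:\Gamma\cap G]\le C(n)$.*

In every dimension, Theorem A fails if $c(n)$ is replaced by a large constant (Theorem D). The products $T^{n-2}\times S^2$ suggest the exponent $\frac12$, but for $n\ge6$ they are not the extremal examples.

Theorem A comes from a volume estimate for each rank. If the diameter is small, then $\pi_1(M)$ is virtually nilpotent [KW], and its rank is the Hirsch length of a nilpotent subgroup of finite index. Put $\beta(n)=\frac{n-1}{n-3}$ for $n\ge4$ and $\beta(2)=\beta(3)=3$, so that $1/\alpha=\min\{2,\beta\}$.

**Theorem B** (Volume and rank). *There are $\epsilon(n),C(n)>0$ with the following property. Let $M$ be a closed $n$-manifold with $\operatorname{Ric}_M\ge-(n-1)$ and $D=\operatorname{diam}(M)\le\epsilon(n)$, and let $k=\operatorname{rank}\pi_1(M)$.*

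*(B1) For $D\le r\le1$,*
$$C(n)^{-1}r^k\le\frac{\operatorname{vol}B(\tilde p,r)}{\operatorname{vol}B(\tilde p,1)}\le C(n)r^k,\qquad\text{and}\qquad \operatorname{vol}B(\tilde p,1)\le C(n)D^{n-k}.$$

*(B2) If $k=n-1$, then $\operatorname{vol}B(\tilde p,1)\le C(n)D^{\beta(n)}$.*

*(B3) If $k=n$, then $\operatorname{vol}B(\tilde p,1)\ge C(n)^{-1}$.*

*Remark 0.1.* Part (B3) is known ([Ro]; cf. [Co], [NZ], [ZZ]). The case $k=0$ of (B1) follows from the diameter ratio theorem of [KW]. A relative of (B1) for groups is Tao's theorem that growth functions are piecewise monomial [Ta]. The main new estimate is (B2).

For $x\in M$, write $\widetilde{\operatorname{vol}}\,B(x,r)$ for the volume of $B(\hat x,r)$, where $\hat x$ is a lift of $x$ to the universal cover of $B(x,r)$. It is at least the volume of the corresponding ball in $\tilde M$.

**Theorem C** (Nilpotent fibrations, linear threshold). *There are $c(n),C(n)>0$ with the following property. Let $M^n$ and $N^m$, $1\le m<n$, be closed manifolds with*
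$$\operatorname{Ric}_M\ge-(n-1),\quad \widetilde{\operatorname{vol}}\,B(x,1)\ge v\ \ \forall x\in M,\quad |\sec_N|\le1,\quad\operatorname{injrad}(N)\ge1.$$
*If $d_{GH}(M,N)<\epsilon\le c(n)v$, then there is a smooth fiber bundle $f:M\to N$ with infra-nilmanifold fiber and affine structure group, and $f$ is a $C(n)\epsilon$-Gromov–Hausdorff approximation (GHA).*

**Theorem D** (Sharpness). *There is $c(n)>0$ such that, for all small $\epsilon$, there are closed non-aspherical $n$-manifolds $M$ with $\operatorname{Ric}_M\ge-(n-1)$ of the following kinds.*

*(D1) For $0\le k\le n-2$: $\pi_1(M)=\mathbb Z^k$, $\operatorname{diam}(M)\le\epsilon$, and $\operatorname{vol}B(\tilde p,1)\ge c(n)\epsilon^{n-k}$.*

*(D2) For $n\ge4$: $\pi_1(M)=\mathbb Z^{n-1}$, $\operatorname{diam}(M)\le\epsilon$, and $\operatorname{vol}B(\tilde p,1)\ge c(n)\epsilon^{\beta(n)}$.*

*(D3) For $4\le m<n$: $d_{GH}(M,\mathbb R^m/4\mathbb Z^m)<\epsilon$, and $\operatorname{vol}B(\tilde x,1)\ge c(n)\epsilon$ for all $\tilde x\in\tilde M$.*

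*Remark 0.2.* The manifolds in (D2) and (D3) come from Anderson's construction [An]; we only compute their scales. We do not claim that Theorem C is optimal for $m\le3$. The dimensional constants in Theorems A–C are not effective.

The idea of (B2) is as follows. If $k=n-1$, then $\tilde M$ carries a harmonic almost splitting map $u$ to $\mathbb R^{n-1}$ whose fibers have length about $v$. On a suitable ball of radius about $D$, the integral of $|\nabla^2u|^2$ is at most of order $vD^{n-1}$. We show that a critical point of $u$ requires an integral of order $v^{n-2}$ when $n\ge4$. So if $v^{n-3}\gg D^{n-1}$, then $\tilde M$ is locally a circle bundle. The local double covers that unwrap these circles can be glued, which contradicts $\pi_1(\tilde M)=1$.

For Theorem C, the additional ingredient is a Harnack inequality for the volumes of small balls in a local cover.

Section 1 collects the results that we quote. Section 2 proves Theorems A–D. The Appendix derives a rate in the Cheeger–Colding construction of splitting maps.

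## 1. Preliminaries

The letters $c,C$ denote positive constants depending only on $n$, and $a\asymp b$ means $ca\le b\le Ca$. For sequences, $a_i\ll b_i$ means $a_i/b_i\to0$. We write $V(x,r)=\operatorname{vol}B(x,r)$, and $\operatorname{avg}$ for an average. Bishop–Gromov comparison and the Cheng–Yau gradient estimate are used freely.

### a. Collapsing with bounded covering geometry

**Theorem 1.1** ([HKRX]). *For $v>0$ there is $\epsilon(n,v)>0$ such that the conclusion of Theorem A holds if $\operatorname{Ric}_M\ge-(n-1)$, $V(\tilde p,1)\ge v$ and $\operatorname{diam}(M)<\epsilon(n,v)$.*

**Theorem 1.2** ([Hu], [Ro, Theorem B]). *Let $M,N$ satisfy the displayed conditions of Theorem C. If $d_{GH}(M,N)<\epsilon\le\epsilon(n,v)$, then there is a smooth fiber bundle $M\to N$ with infra-nilmanifold fiber and affine structure group. It is a $\Psi(\epsilon|n,v)$-GHA, where $\Psi\to0$ as $\epsilon\to0$ with $n,v$ fixed.*

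### b. Ricci limit spaces and splitting maps

For a harmonic map $u$ to $\mathbb R^k$, let $E(u)$ be the norm of the matrix $(\langle\nabla u^a,\nabla u^b\rangle-\delta_{ab})$.

**Theorem 1.3** ([Co], [CC1–3]; for (1.3.3) see also [KW, Lemma 2.1]). *Let $(X_i,x_i)\to(Y,y)$ be pointed $n$-manifolds with $\operatorname{Ric}\ge-o(1)$ and $\bar B(x_i,R_i)$ compact, where $R_i\to\infty$.*

*(1.3.1) Every line in $Y$ splits off isometrically.*

*(1.3.2) If $Y=\mathbb R^k\times Z$, then there are harmonic $u_i:B(x_i,10)\to\mathbb R^k$, converging to the projection, with $|\nabla u_i|\le C$ and $\operatorname{avg}(E(u_i)+|\nabla^2u_i|^2)\to0$.*

*(1.3.3) Let $u_i:B(x_i,R_i)\to\mathbb R^k$ be harmonic with $u_i(x_i)=0$, $|\nabla u_i|\le C$, and $\operatorname{avg}_{B(x_i,R)}E(u_i)\to0$ for every $R$. Then $Y=\mathbb R^k\times Z$, and a subsequence of $u_i$ converges to the projection.*

*(1.3.4) Either $V(x_i,1)\to0$ and $\dim_HY\le n-1$, or the volume measures converge to the nonzero measure $\mathcal H^n$ and the singular set of $Y$ has Hausdorff dimension at most $n-2$.*

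*(1.3.5) $Y$ has a regular point $z$. If its tangent cone is $\mathbb R^k$ and $\nu$ is a renormalized limit measure, then $\nu(B(z,t/2))/\nu(B(z,t))\to2^{-k}$ as $t\to0$.*

**Theorem 1.4** ([CJN, Theorem 7.10 and its proof], [HH, Theorem 1.5]). *If $Y=\mathbb R^n$ in (1.3.3), then $du_i$ has rank $k$ at $x_i$ for large $i$.*

When $\operatorname{Ric}\ge-(n-1)$ and $B=B(x,t)$ with $t\le1$, the Poincaré, segment and Bochner inequalities read ([Bu], [CC1])
$$\operatorname{avg}_B|f-\operatorname{avg}_Bf|\le Ct\operatorname{avg}_B|\nabla f|,\tag{1.5}$$
$$\operatorname{avg}_{(y,z)\in B\times B}\int_{[y,z]}H\le Ct\operatorname{avg}_{B(x,2t)}H,\tag{1.6}$$
$$t^2\operatorname{avg}_B|\nabla^2u|^2\le C\operatorname{avg}_{B(x,2t)}E(u)+Ct^2.\tag{1.7}$$
Here $H\ge0$, $[y,z]$ is a minimal geodesic, and $u$ is harmonic with $|\nabla u|\le C$. Completeness may be replaced by compactness of $\bar B(x,10t)$.

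### c. Growth of groups and almost homogeneous spaces

**Theorem 1.8** ([BT, Theorem 1.1]). *For $K\ge1$ there are $j_0,K'$ with the following property. Let $S$ be a finite symmetric subset of a group, containing the identity. If $|S^{2j+1}|\le K|S^j|$ for some $j\ge j_0$, then $|S^{ql}|\le(K')^q|S^l|$ for all $l\ge j$ and $q\in\mathbb N$.*

**Theorem 1.9** ([Za]). *Let $(X_i,x_i)\to(Y,y)$ be proper geodesic spaces with discrete isometry groups $\Gamma_i$ such that $\operatorname{diam}(X_i/\Gamma_i)\to0$. If $Y$ has finite topological dimension, then it is a connected nilpotent Lie group with an invariant metric, and $\pi_1(Y)$ is a subgroup of a quotient of $\pi_1(X_i)$ for large $i$.*

We also use the Montgomery–Zippin theorem: a finite-dimensional homogeneous proper geodesic space is a manifold.

**Theorem 1.10** ([Gr2], [Pa]). *If $M$ is closed and $\tilde M$ has polynomial volume growth, then $\pi_1(M)$ is virtually nilpotent. As $r\to\infty$, the spaces $(r^{-1}\tilde M,x)$ converge to a space homeomorphic to $\mathbb R^k$, where $k=\operatorname{rank}\pi_1(M)$.*

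## 2. Proof of Theorems A–D

### a. The universal cover above the scale of the diameter

Let $\mathcal M$ be the class of closed $n$-manifolds with $\operatorname{Ric}\ge-(n-1)$ and diameter $D\le\epsilon_0(n)$, where $\epsilon_0$ is fixed in the next proof. The scales $r_i$ below may be arbitrarily large.

**Lemma 2.1.** *Let $M_i\in\mathcal M$ and $r_i\gg D_i$. Then a subsequence of $(r_i^{-1}\tilde M_i,x_i)$ converges to a proper space $Y$ homeomorphic to $\mathbb R^d$, with $d\le C$. If $r_i^{-1}\tilde M_i$ has $\operatorname{Ric}\ge-o(1)$, then $Y$ is isometric to $\mathbb R^d$.*

*Proof.* For $M\in\mathcal M$ and $x\in\tilde M$, let $\Gamma(t)=\{\gamma\in\pi_1(M):d(\gamma x,x)\le t\}$ and $S=\Gamma(3D)$. Subdividing geodesics gives $\Gamma(jD)\subset S^j\subset\Gamma(3jD)$. Counting translates of the Dirichlet domain gives
$$V(x,(j-1)D)\le|S^j|\operatorname{vol}(M)\le V(x,(3j+1)D).$$
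Hence $|S^{2j+1}|\le K(n)|S^j|$ if $j\ge2$ and $(6j+4)D\le1$. Take $j=\max\{2,j_0(K)\}$ and $\epsilon_0=1/(6j+4)$. For $t\ge1$ and $l=\lfloor t/4D\rfloor\ge j$, Theorem 1.8 gives
$$V(x,2t)\le|S^{13l}|\operatorname{vol}(M)\le C|S^l|\operatorname{vol}(M)\le CV(x,t).$$
So $\tilde M$ is uniformly doubling at all scales. A limit $Y$ therefore exists and has dimension at most $C$. By Theorem 1.9 it is a simply connected nilpotent Lie group.

If $\operatorname{Ric}\ge-o(1)$, write $Y=\mathbb R^k\times Z$, where $Z$ contains no line. Isometries preserve this splitting, so $Z$ is homogeneous. Having no line, it is compact. Thus $Z$ is a closed contractible manifold, hence a point. ∎

For a subset $U$ of a metric space, let $P_r(U)$ be the Rips complex, whose simplices are the finite subsets of $U$ of diameter $<r$. Let $B(U,R)$ be the $R$-neighborhood of $U$. Homology is reduced, with coefficients in $\mathbb Z_2$. The next two proofs use standard devices of controlled topology (cf. [Pe]).

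**Lemma 2.2.** *For $q\ge0$ there is $C_q=C_q(n)\ge1$ with the following property. Let $M\in\mathcal M$, $U\subset\tilde M$ and $C_qD\le r\le R$. If a $q$-cycle of $P_r(U)$ bounds in $P_R(U)$, then it bounds in $P_{C_qr}(B(U,C_qR))$.*

*Proof.* We first show:

(2.2.1) For $A\ge1$ there are $\delta\in(0,\frac12)$ and $A'\ge A$ such that the inclusion $P_{\delta R}(B(x,AR))\to P_{R/2}(B(x,A'R))$ is null-homotopic whenever $D\le\delta R$.

Otherwise take counterexamples with $\delta_i\to0$ and $A_i'\to\infty$, rescaled so that $R=1$. By Lemma 2.1 they subconverge to a contractible space $(Y,y)$. Sample a contraction of $\bar B(y,A+1)$ at finitely many sufficiently close times, and transfer the resulting maps to $\tilde M_i$ by GHAs. By uniform continuity, for large $i$ this gives a chain of successively contiguous simplicial maps from the inclusion to a constant map. Their images lie in a ball of radius independent of $i$. This is a contradiction.

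We now induct on $q$. For $q=0$, subdivide geodesics. Assume the lemma in degrees $j<q$. Since $P_{2R}(B(x,R))$ is a full simplex, every $j$-cycle of $P_r(B(x,R))$ then bounds in $P_{C_jr}(B(x,3C_jR))$ when $C_jD\le r\le R$.

Let $\theta\in(0,1)$ and $\theta R\ge D\max_{j<q}C_j$. We define a chain map $T_R$ on the $(q+1)$-skeleton of $P_R(\tilde M)$. It is the identity on $P_{\theta R}(\tilde M)$. For the other simplices $\sigma$, in order of dimension, $T_R\sigma$ is a filling of $T_R\partial\sigma$, chosen as follows. Let $x$ be a vertex of $\sigma$.

- If $\dim\sigma\le q$, the induction hypothesis provides a filling in $P_{K\theta R}(B(x,KR))$, where $K=K(n,q)\ge1$ does not depend on $\theta$.
- If $\dim\sigma=q+1$, then $T_R\partial\sigma$ lies in $P_{K\theta R}(B(x,(K+1)R))$. Take $\delta,A'$ from (2.2.1) with $A=K+1$, and fix $\theta=\delta/K$. Then there is a filling in $P_{R/2}(B(x,A'R))$.

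Thus $T_R$ maps into $P_{R/2}(\tilde M)$ and moves supports by at most $A'R$.

Given a filling in $P_R(U)$ of a $q$-cycle of $P_r(U)$, apply $T_{R'}$ for $R'=R,R/2,\dots$ as long as $\theta R'\ge r$. These maps fix the cycle. We end with a filling in $P_{r/\theta}(B(U,2A'R))$. ∎

For abelian covers, a statement related to the next one is proved in [HHWZ]; see also [Ro, Theorem C] and [ZZ].

**Lemma 2.3.** *In Lemma 2.1, $d=\operatorname{rank}\pi_1(M_i)$ for all large $i$ in the subsequence.*

*Proof.* Let $\mathcal F$ be the set of all pointed limits arising in Lemma 2.1. It is compact, by uniform doubling and a diagonal argument. Transferring finite chains by GHAs shows that Lemma 2.2 holds in every space of $\mathcal F$, for all $0<r\le R$, with $2C_q$ in place of $C_q$.

We claim that dimension is locally constant on $\mathcal F$. Suppose that $(Y_j,y_j)\to(Y,y)$ in $\mathcal F$ and $\dim Y_j=l\ne\dim Y$. Both dimensions are positive, since each space in $\mathcal F$ is either a point or unbounded. Identify each space homeomorphically with a Euclidean space. Choose $A>3$ and a closed Euclidean annulus $Q$ with
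$$\{A-1\le d(y,\cdot)\le A+2\}\subset Q\subset Y\setminus B(y,2).$$
Put $\eta=1/(8C_{l-1})$. Since $Q$ is a compact polyhedron with $\tilde H_{l-1}(Q)=0$, there is $\eta'\in(0,\eta)$ such that every $(l-1)$-cycle of $P_{\eta'}(Q)$ bounds in $P_\eta(Q)$.

Fix a large $j$. Triangulate $Y_j$ affinely so that the $l$-simplices meeting $\bar B(y_j,A)$ have diameter $<\delta<\eta'/2$. Let $\zeta$ be the boundary of their sum. It generates $\tilde H_{l-1}(Y_j\setminus\{y_j\})$.

Transfer $\zeta$ to $P_{\eta'}(Q)$, fill it, and transfer the filling back. The round trip is contiguous to the identity. Hence $\zeta$ bounds in $P_{2\eta}(U)$ for a bounded set $U\subset Y_j\setminus B(y_j,1)$ independent of $\delta$. By Lemma 2.2, it bounds in $P_{2C_{l-1}\delta}(B(U,\frac12))$. For small $\delta$, the affine simplices spanned by this filling miss $y_j$. This contradiction proves the claim.

So the sets $\mathcal F_l=\{Y\in\mathcal F:\dim Y=l\}$ are finitely many disjoint compact sets. By Lemma 2.1, the continuous path $r\mapsto(r^{-1}\tilde M_i,x_i)$, $r\ge r_i$, lies in an $o(1)$-neighborhood of $\mathcal F$. For large $i$ it therefore stays near $\mathcal F_d$. Its limit as $r\to\infty$ lies in $\mathcal F$, hence in $\mathcal F_d$. Now apply Theorem 1.10. ∎

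### b. Volume along splitting maps

Fix a smooth nonincreasing function $\phi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $w:U\to\mathbb R^k$ be harmonic, let $\{|w|\le t_0\}$ be compact in $U$, and let $F:U\to[0,1]$ be Lipschitz. Then for $0<t<t_0$,
$$\left|\frac d{dt}\,t^{-k}\!\int_UF\,\phi\Big(\frac{|w|}t\Big)\right|\le Ct^{-k-1}\int_{\{|w|\le t\}}\Big(E(w)+t\sum_a|\langle\nabla F,\nabla w^a\rangle|\Big).\tag{2.4}$$
This is the computation behind the classical monotonicity formula. The derivative equals $-t^{-k-1}\int F(k\phi+\phi'|w|/t)$. On the other hand, the divergence of $F\phi\sum_aw^a\nabla w^a$ has integral zero, and it equals
$$F\phi\sum_a|\nabla w^a|^2+\frac{F\phi'}{t|w|}\sum_{a,b}w^aw^b\langle\nabla w^a,\nabla w^b\rangle+\phi\sum_aw^a\langle\nabla F,\nabla w^a\rangle.$$
Comparing the two expressions gives (2.4).

In this subsection, $\operatorname{Ric}\ge-(n-1)$, $R\le1$, $\bar B(y,10R)$ is compact, and $u:B(y,2R)\to\mathbb R^k$ is harmonic with $|\nabla u|\le C$. Put
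$$e_y(t)=\operatorname{avg}_{B(y,t)}E(u),\qquad h_y(t)=t\big(\operatorname{avg}_{B(y,t)}|\nabla^2u|^2\big)^{1/2},$$
and define the *stopping radius*
$$s_y=\max\{d(y,z):\ d(y,z)\le R,\ |u(z)-u(y)|\le\tfrac12d(y,z)\}.$$
If $k<n$, then $du$ has a kernel at $y$, so $s_y>0$. Since $|\nabla E(u)|\le C|\nabla^2u|$, (1.5) gives
$$|e_y(t')-e_y(t)|\le Ch_y(t),\qquad t/2\le t'\le t\le R.\tag{2.5}$$
The next two lemmas adapt ideas from the rectifiability proof in [CC3] and the rescaling theorem in [KW].

**Lemma 2.6.** *If $r>0$, $s_y\le r\le R$ and $\int_r^Re_y(t)\frac{dt}t\le1$, then $r^{-k}V(y,r)\asymp R^{-k}V(y,R)$.*

*Proof.* We may assume $r<R/4$. Let $w=u-u(y)$ on $U=B(y,R)$. For $r\le t\le R/4$, the gradient bound and the definition of $s_y$ give
$$B(y,ct)\subset\{|w|\le t/2\},\qquad\{|w|\le t\}\subset\bar B(y,2t).$$
Thus $J(t)=t^{-k}\int_U\phi(|w|/t)\asymp t^{-k}V(y,t)$. By (2.4) with $F=1$, we have $|(\log J)'(t)|\le Ce_y(2t)/t$. Integrate from $r$ to $R/4$. ∎

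**Lemma 2.7.** *Suppose that $Y=\mathbb R^k$ in Theorem 1.3. Then there are $y_i\in B(x_i,1)$ and harmonic $u_i:B(y_i,2)\to\mathbb R^k$ with $|\nabla u_i|\le C$ such that, for $R=1$,*
$$s_{y_i}\to0,\qquad\sup_{0<t\le1}t^{-1}\big(e_{y_i}(t)+h_{y_i}(t)\big)\to0.$$

*Proof.* Take $u_i$ from (1.3.2). By the weak $(1,1)$ maximal inequality, there are $y_i\in B(x_i,1)$ with
$$\sup_{t\le1}\operatorname{avg}_{B(y_i,t)}\big(E(u_i)+|\nabla^2u_i|^2\big)\to0.$$
This gives the estimate for $h$, and shows that $E(u_i)(y_i)\to0$. After composing $u_i$ with linear maps tending to the identity, we have $E(u_i)(y_i)=0$. Summing (2.5) over $t,t/2,t/4,\dots$ then gives the estimate for $e$. Finally, $s_{y_i}\to0$ because $u_i$ converges to an isometry. ∎

**Lemma 2.8.** *Let $u_i:B(y_i,2R_i)\to\mathbb R^{n-1}$ be maps as above, with stopping radii $s_i\ll R_i$, and suppose that $\sup_{s_i\le t\le R_i}e_{y_i}(t)\to0$. Then $\liminf s_i^{-n}V(y_i,s_i)>0$, and $du_i$ has rank $n-1$ at $y_i$ for large $i$.*

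*Proof.* We may pass to subsequences. Rescale distances and $u_i-u_i(y_i)$ by $s_i^{-1}$. By (1.3.3), the maps converge to the projection $w$ of a space $Y=\mathbb R^{n-1}\times Z$. Some point at distance $1$ from the base point has $|w|\le\frac12$, so $Z$ is not a point. Hence $Y$ contains the product of $\mathbb R^{n-1}$ with a segment. By (1.3.4), the sequence does not collapse.

The singular set of $Y$ is invariant under translations of $\mathbb R^{n-1}$ and has dimension at most $n-2$. It is therefore empty. Rescale further by factors tending to infinity sufficiently slowly. The limit becomes $\mathbb R^n$ and the hypothesis of (1.3.3) persists, so Theorem 1.4 applies. ∎

### c. Proof of Theorems A and B

*Proof of Theorem B.* The second assertion of (B1) follows from the first at $r=D$, since $V(\tilde p,D)\le CD^n$.

Suppose that one of the other assertions fails along a sequence $M_i$, with $D_i\to0$ and constants tending to infinity. In the case of (B1), the offending radii tend to $0$ by volume comparison. Rescaling by $\lambda\ge1$ changes the ratios in question by factors bounded in terms of $\lambda$ and $n$. After rescaling by $\lambda_i\to\infty$ sufficiently slowly, we may thus assume in addition that $\operatorname{Ric}_{M_i}\ge-o(1)$.

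By Lemmas 2.1 and 2.3, after passing to a subsequence,
$$(\tilde M_i,\tilde p_i)\to\mathbb R^k,\qquad k=\operatorname{rank}\pi_1(M_i).$$
By (1.3.4), (B3) does not fail. Take $y_i,u_i$ from Lemma 2.7, with $u_i(y_i)=0$, and put $v_i=V(\tilde p_i,1)\asymp V(y_i,1)$.

*Step 1. Proof of (B1).* We claim that $s_{y_i}\le LD_i$ for some $L\ge1$ independent of $i$.

Suppose that $D_i\ll s_{y_i}$ along a subsequence, and rescale by $s_{y_i}^{-1}$. By Lemma 2.1 and (1.3.3), the maps subconverge to an orthogonal projection $w$ between Euclidean spaces. By the definition of $s_{y_i}$, we have $|w(z)|\ge|z|/2$ for $|z|>1$, so $w$ is an isometry. But $|w(z)|\le\frac12$ for some unit vector $z$. This contradiction proves the claim.

Lemma 2.6 now gives
$$V(y_i,r)\asymp v_ir^k,\qquad LD_i\le r\le1.\tag{2.9}$$
A deck translate of $y_i$ lies within $D_i$ of $\tilde p_i$. Hence $V(\tilde p_i,r)/(v_ir^k)$ is bounded above and away from zero on $[D_i,1]$, independently of $i$. So (B1) does not fail.

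It remains to exclude the case $k=n-1$ and $D_i^\beta\ll v_i$. Choose $R_i$ with $D_i\ll R_i\ll1$ and $R_i^\beta\ll v_i$. By (2.9), $v_i\le CLD_i\ll R_i$. We now drop the index $i$.

At scale $R$, the map $u$ again subconverges to an orthogonal projection between Euclidean spaces. This projection is injective because $s_y\ll R$. Therefore
$$\big||u(z)-u(z')|-d(z,z')\big|=o(R)\quad\text{uniformly on }B(y,3R).\tag{2.10}$$

*Step 2. The map $u$ is a submersion on $B(y,R)$.* Let $z\in B(y,R)$, and define $s_z$ using the radius $R$. All estimates below are uniform in $z$. By (2.10), $s_z\ll R$. By (2.9) and Lemma 2.7,
$$V(z,R)\asymp vR^{n-1},\qquad e_z(R)\le CR,\qquad\int_{B(z,R)}|\nabla^2u|^2\le CvR^{n-1}.$$
Put $\tau=(R^\beta v)^{1/2}$ and $r_0=\max\{s_z,\tau\}$. Then $R^\beta\ll\tau\ll v$ and $r_0\ll R$. By Lemma 2.6, there is $c_1=c_1(n)>0$ such that, for $r\in[r_0,R]$,
$$\int_r^Re_z(t)\frac{dt}t\le1\quad\Longrightarrow\quad V(z,r)\ge2c_1vr^{n-1}.\tag{2.11}$$

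Suppose that $r\in[r_0,R]$ and that $V(z,t)\ge c_1vt^{n-1}$ for all $t\in[r,R]$. For these $t$,
$$h_z(t)^2\le CR^{n-1}t^{3-n}\le CR^\beta/t.$$
Indeed, $R^{n-1}t^{3-n}$ equals $(R^\beta/t)^{n-3}$ if $n\ge4$, and $(R^3/t)(t/R)^{4-n}$ if $n\le3$. Since $\beta\le3$, we also have $R\le(R^\beta/t)^{1/2}$. Summing (2.5) from $R$ down to $t$ gives
$$e_z(t)\le C(R^\beta/t)^{1/2},\qquad r\le t\le R.\tag{2.12}$$
The integral in (2.11) is then at most $C(R^\beta/\tau)^{1/2}=o(1)$, and so $V(z,r)\ge2c_1vr^{n-1}$.

By continuity, starting from $r=R$, the volume bound and (2.12) hold on all of $[r_0,R]$. In particular
$$c_1vr_0^{n-1}\le V(z,r_0)\le Cr_0^n.$$
Thus $r_0\ge cv>\tau$, which forces $r_0=s_z$. By (2.12), Lemma 2.8 applies to any sequence of points $z_i\in B(y_i,R_i)$. This proves Step 2 for large $i$.

*Step 3. A nontrivial double cover of $\tilde M$.* Let $U(t)=\{z\in B(y,R):|u(z)|<t\}$ for $t\le R/2$. By (2.10),
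$$B(y,t-o(R))\subset U(t)\subset B(y,t+o(R)).$$
So $u$ is a proper submersion of $U(R/2)$ onto a ball in $\mathbb R^{n-1}$, and hence a trivial bundle. Its fiber $\Sigma$ over $0$ is a closed $1$-manifold lying in a connected ball $B(y,o(R))\subset U(R/2)$. Therefore $\Sigma$ is a single circle.

For each $z\in\tilde M$, choose a deck transformation $\gamma_z$ with $d(\gamma_zy,z)\le D$. Let $\mathcal C_z$ be the nontrivial double cover of $\gamma_zU(R/2)$. It is nontrivial over the circle $\gamma_z\Sigma\subset B(z,o(R))$.

Put $\rho=R/100$, and let $d(z,z')<\rho$. Both $\mathcal C_z$ and $\mathcal C_{z'}$ are defined over $\gamma_zU(4\rho)\cong B^{n-1}\times S^1$. This set contains $B(z,3\rho)$, and hence both circles. So the two covers are nontrivial over it, and therefore isomorphic there. Choose isomorphisms
$$\psi_{zz'}:\mathcal C_{z'}\to\mathcal C_z\quad\text{over }B(z,2\rho)\cup B(z',2\rho),$$
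with $\psi_{zz}=\operatorname{id}$ and $\psi_{z'z}=\psi_{zz'}^{-1}$.

For a simplex $\{z,z',z''\}$ of $P_\rho(\tilde M)$, the composition $\psi_{zz'}\psi_{z'z''}\psi_{z''z}$ is defined over the union of the three $\rho$-balls, which is connected. It is either the identity or the exchange of sheets, and so it defines $\omega(z,z',z'')\in\mathbb Z_2$. Exchanging sheets commutes with all isomorphisms. Evaluating over one vertex of a $3$-simplex therefore shows that $\omega$ is a $2$-cocycle.

Put $r=\rho/C_2$, so that $r\gg D$. By Lemma 2.2, every $2$-cycle of $P_r(\tilde M)$ bounds in $P_\rho(\tilde M)$. Hence $\omega$ restricts to a coboundary on $P_r(\tilde M)$. After composing some of the $\psi_{zz'}$ with the exchange of sheets, they satisfy the cocycle condition on $P_r(\tilde M)$.

The covers $\mathcal C_z|_{B(z,r/2)}$ now glue to a double cover of $\tilde M$. For large $i$ we have $\gamma_z\Sigma\subset B(z,r/2)$, so this cover is nontrivial. But $\tilde M$ is simply connected. This contradiction proves (B2). ∎

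*Proof of Theorem A.* Since $v\le C$, Theorem B applies if $c(n)$ is small. By (B1), $k\le n$. If $k<n$, then (B1) and (B2) give
$$v\le CD^{\min\{2,\beta\}}=CD^{1/\alpha}<C\,c(n)^{1/\alpha}v,$$
which is false for small $c(n)$. So $k=n$, and $V(\tilde p,1)\ge C^{-1}$ by (B3). After decreasing $c(n)$ once more, Theorem 1.1 applies with this dimensional lower bound on volume. ∎

### d. Proof of Theorem C

Let $M,N$ satisfy the curvature and injectivity radius conditions of Theorem C, with $d_{GH}(M,N)<\epsilon$. The following lemma is proved in the Appendix.

**Lemma 2.13.** *Let $y\in M$ and $t>0$, and suppose that $\eta=\epsilon/t+t\le c$. Then there is a harmonic map $b:B(y,20t)\to\mathbb R^m$ with*
$$\big||b|-d(y,\cdot)\big|\le C\eta t,\qquad\operatorname{avg}_{B(y,10t)}\big(E(b)+t^2|\nabla^2b|^2\big)\le C\eta.$$

Let $(\hat B,\hat x)$ be the universal cover of $B(x,1)$. We next compare small balls at different points of $\hat B$. The use of Hessian estimates for such a comparison goes back to [CN] and [KW].

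**Lemma 2.14.** *There is $L=L(n)$ such that $V(\hat y,r)\asymp V(\hat x,r)$ whenever $L\epsilon\le r\le1/L$ and $\hat y\in B(\hat x,\frac1{4L})$.*

*Proof.* We choose $L$ at the end; until then, constants do not depend on it. For $q\in B(x,\frac12)$ with lift $\hat q$, put
$$f(q)=\log\int_{\hat B}\phi\big(d(\hat q,z)/r\big)\,dz.$$
This is independent of the lift. Moreover $e^{f(q)}\asymp V(\hat q,r)$ and $|\nabla f|\le C/r$.

Let $y\in B(x,\frac1{4L})$ and $r\le t\le1/L$, and take $b$ from Lemma 2.13. We claim that
$$\int_{B(y,4t)}|\langle\nabla f,\nabla b^a\rangle|\le C\int_{B(y,10t)}|\nabla^2b|.\tag{2.14.1}$$
Lift $b$, and write $K(\hat q,z)=\phi(d(\hat q,z)/r)$. Since $b^a$ is harmonic, $\int\langle\nabla_zK,\nabla b^a(z)\rangle\,dz=0$. Therefore
$$\langle\nabla e^f,\nabla b^a\rangle(\hat q)=\int\big(\langle\nabla_{\hat q}K,\nabla b^a(\hat q)\rangle+\langle\nabla_zK,\nabla b^a(z)\rangle\big)\,dz.$$
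By the first variation formula, for almost every $z$ the integrand is $r^{-1}\phi'\int_\gamma\nabla^2b^a(\dot\gamma,\dot\gamma)$, where $\gamma=[\hat q,z]$. For $p\in B(y,4t)$ with lift $\hat p$, the segment inequality (1.6) then gives
$$\int_{B(\hat p,r)}|\langle\nabla f,\nabla b^a\rangle|\le C\int_{B(\hat p,4r)}|\nabla^2b|.$$

Let $n(s)$ be the number of lifts of $p$ in $B(\hat p,s)$. Each point of $B(p,r/2)$ has at least $n(r/2)$ lifts in $B(\hat p,r)$, and each point has at most $n(8r)$ lifts in $B(\hat p,4r)$. The lifts of $p$ in $B(\hat p,8r)$ are covered by at most $C$ balls of radius $r/2$ centered at lifts of $p$, so $n(8r)\le Cn(r/2)$. Thus
$$\int_{B(p,r/2)}|\langle\nabla f,\nabla b^a\rangle|\le C\int_{B(p,4r)}|\nabla^2b|.$$
Summing over a maximal $r/2$-separated subset of $B(y,4t)$ proves (2.14.1).

Now put $F=\min\{1,|f-f(y)|/L\}$ and
$$J_F(t)=t^{-m}\int F\,\phi\big(d(y,\cdot)/t\big).$$
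Define $J_1$ in the same way with $1$ in place of $F$, so that $J_1(t)\asymp t^{-m}V(y,t)$.

Replacing $d(y,\cdot)$ by $|b|$ on $B(y,4t)$ changes $J_F(t)$ and $J_F(2t)$ by at most $C\eta J_1(t)$. For large $L$, the set $\{|b|\le2t\}$ is compact in $B(y,4t)$. So (2.4), (2.14.1) and Lemma 2.13 give
$$|J_F(2t)-J_F(t)|+|J_1(2t)-J_1(t)|\le C(\epsilon/t+t)^{1/2}J_1(t).$$
Hence the weighted mean $\bar F=J_F/J_1\in[0,1]$ satisfies
$$|\bar F(2t)-\bar F(t)|\le C(\epsilon/t+t)^{1/2}.$$
The gradient bound on $f$ gives $\bar F(r)\le C/L$. Summing over $t=2^jr\le1/L$, we obtain $\bar F(T)\le CL^{-1/2}$ for some $T\in(1/L,2/L]$.

The ball $B(x,\frac1{4L})$ lies in $B(y,T/2)$ and has volume comparable to $V(y,T)$. So the set where $|f-f(y)|\ge L$ occupies a fraction at most $CL^{-1/2}$ of $B(x,\frac1{4L})$. Fix $L$ so that this fraction is less than $\frac12$. Applying this to both $y$ and $x$ gives $|f(y)-f(x)|<2L$. ∎

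*Proof of Theorem C.* We claim that there is $L_1=L_1(n)$ such that, for all $x\in M$,
$$V(\hat x,r)\ge r^n/L_1\qquad\text{whenever }L_1\epsilon\le r\le v/L_1.\tag{2.15}$$
Otherwise there are examples with $\epsilon_i\ll r_i\ll v_i$ and $V(\hat x_i,r_i)\ll r_i^n$. By Lemma 2.14 and volume comparison,
$$V(\hat y_i,t_i)\ll t_i^n\qquad\text{whenever }d(\hat y_i,\hat x_i)\to0\text{ and }r_i\le t_i\to0.\tag{2.16}$$

Put $\Theta(\hat y,t)=t^{1-n}V(\hat y,t)$, so that $\Theta(\hat y,t)\le Ct$. Choose $\rho_i\to0$ with $\rho_iv_i\gg r_i$, and let $R_i$ maximize $\Theta(\hat x_i,\cdot)$ on $(0,\rho_i]$. Then
$$CR_i\ge\Theta(\hat x_i,R_i)\ge c\rho_iv_i\gg r_i.$$
Let $(Y,\nu)$ be a renormalized measured limit of $(R_i^{-1}\hat B_i,\hat x_i)$. By maximality and Lemma 2.14, $\nu(B(z,t))\le Ct^{n-1}$ for all $z\in Y$ and $t\le1$. By (1.3.5), the tangent cone at a regular point is $\mathbb R^k$ with $k\ge n-1$.

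A diagonal argument gives points $\hat z_i$ with $d(\hat z_i,\hat x_i)\to0$, and scales $R_i'=\theta_iR_i$ with $\theta_i\to0$ slowly, such that
$$\big((R_i')^{-1}\hat B_i,\hat z_i\big)\to\mathbb R^k,\qquad\Theta(\hat z_i,R_i')\ge c\theta_i\Theta(\hat x_i,R_i)\gg r_i.$$
In particular $R_i'\gg r_i$. By (2.16) and (1.3.4), $k=n-1$.

Apply Lemma 2.7 to this sequence. Let $\hat y_i$ be the resulting points, and let $s_i$ be their stopping radii, measured in the original metric. By Lemma 2.6,
$$Cs_i\ge\Theta(\hat y_i,s_i)\asymp\Theta(\hat z_i,R_i')\gg r_i.$$
Lemma 2.8 now contradicts (2.16). This proves (2.15).

Choose $L_2\ge L_1$ with $1/L_2\le\epsilon(n,1/L_1)$, and put $r=L_2\epsilon$. If $c(n)$ is small, then $r\le\min\{1,v/L_1\}$. The universal cover of $B(x,r)$ covers a component of the preimage of $B(x,r)$ in $\hat B$. Hence
$$\widetilde{\operatorname{vol}}\,B(x,r)\ge V(\hat x,r)\ge r^n/L_1.$$
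Apply Theorem 1.2 to $r^{-1}M$ and $r^{-1}N$, and scale back. ∎

### e. Proof of Theorem D

For (D1), rescale a fixed product $T^k\times S^{n-k}$ to diameter $\epsilon$.

For the other examples we follow [An]. Let $d\ge3$ and $0<a\le\rho/4$. Consider
$$g=\frac{dr^2}{W}+W\,d\theta^2+r^2g_{S^{d-1}},\qquad W(r)=1-\phi(r/\rho)\Big(\frac ar\Big)^{d-2},\qquad r\ge a,$$
where $\theta$ has period $4\pi/W'(a)=4\pi a/(d-2)$. This is a smooth metric on $\mathbb R^2\times S^{d-1}$. Its Ricci eigenvalues are
$$-\frac{W''}2-\frac{(d-1)W'}{2r},\qquad\frac{(d-2)(1-W)}{r^2}-\frac{W'}r.$$
Both vanish outside $\rho/2\le r\le\rho$, and so $|\operatorname{Ric}|\le Ca^{d-2}\rho^{-d}$.

For $r\ge\rho$ the metric is the flat product. We may therefore replace $B(0,\rho)\times S^1$ in $(\mathbb R^d/4\rho\mathbb Z^d)\times S^1$ by the region $\{r<\rho\}$. The result is a closed $(d+1)$-manifold $Z$ with
$$\pi_1(Z)=\mathbb Z^d,\qquad\operatorname{diam}(Z)\le C\rho,\qquad\operatorname{vol}(Z)\asymp a\rho^d.$$

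For (D2), take $M=Z$ with $d=n-1$, $\rho=c\epsilon$ and $a=c\rho^{d/(d-2)}$. Then $|\operatorname{Ric}|\le n-1$. The standard generators of $\mathbb Z^d$ move $\tilde p$ by at most $C\rho$, so $B(\tilde p,1)$ contains at least $c\rho^{-d}$ disjoint fundamental domains. Hence $V(\tilde p,1)\ge ca\ge c\epsilon^{\beta(n)}$.

For (D3), take $d=m\ge4$, $\rho=1$ and $a=c\epsilon$. The projection $Z\to T^m$ is $1$-Lipschitz and has $a$-dense image. Its fibers, and the region $\{r\le2a\}$, have diameter at most $Ca$. Lifting the parts of a minimal segment of $T^m$ that lie outside $B(0,2a)$ increases their length by at most
$$C\int_{2a}^1(a/r)^{m-2}\,dr\le Ca.$$
So $d_{GH}(Z,T^m)\le Ca$. By volume comparison, every ball of radius $\frac12$ in $Z$ has volume at least $ca$. Let $M$ be the product of $Z$ with a flat $(n-m-1)$-torus of diameter at most $a$.

In all three cases $\pi_1(M)=\mathbb Z^k$ with $k<n$. Since $H_n(M;\mathbb Z_2)\ne0$, the manifold $M$ is not aspherical. In particular, it is neither an infra-nilmanifold nor an infra-nilmanifold bundle over a torus. ∎

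## Appendix

*Proof of Lemma 2.13* (cf. [CC1]). Let $\Phi:M\to N$ be a $C\epsilon$-GHA. On $B=B(y,100t)$, put $w=\exp_{\Phi(y)}^{-1}\circ\,\Phi$. Then $\big||w|-d(y,\cdot)\big|\le C\epsilon$.

For a unit vector $\xi\in T_{\Phi(y)}N=\mathbb R^m$, choose $q_\pm\in M$ with $\Phi(q_\pm)$ within $C\epsilon$ of $\exp(\mp\xi/2)$. Put $d_\pm=d(q_\pm,\cdot)-d(q_\pm,y)$. Hessian comparison in $N$ and Laplacian comparison in $M$ give, on $B$,
$$|d_\pm\mp\xi\cdot w|\le C(\epsilon+t^2)=C\eta t,\qquad\Delta d_\pm\le C.$$
Laplacians are understood as distributions. The function $\psi=(200t)^2-(100t-d_+)^2$ satisfies $0\le\psi\le Ct^2$ and $\Delta\psi\le-2+Ct\le-1$.

Let $b_\xi$ be harmonic on $B$ with $b_\xi-d_+\in W_0^{1,2}(B)$. The maximum principle, applied to the superharmonic functions $d_+-b_\xi+C\psi$ and $d_-+b_\xi+C\psi$, gives $|b_\xi-d_+|\le C\eta t$.

Thus $H=b_\xi-d_++C\eta t$ satisfies $0\le H\le C\eta t$ and $\Delta H\ge-C$. The Caccioppoli inequality yields
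$$\operatorname{avg}_{B(y,20t)}|\nabla H|^2\le C(\eta^2+\eta t)\le C\eta^2.$$
Since $|\nabla d_+|=1$ almost everywhere, $\operatorname{avg}_{B(y,20t)}\big||\nabla b_\xi|^2-1\big|\le C\eta$.

Let $b=(b_{\xi_1},\dots,b_{\xi_m})$ for an orthonormal basis $\xi_1,\dots,\xi_m$. Then $|b-w|\le C\eta t$, which gives the first assertion. For every unit $\xi$, the harmonic function $b_\xi-\xi\cdot b$ is bounded by $C\eta t$. So on $B(y,20t)$ its gradient is at most $C\eta$, and similarly $|\nabla b|\le C$. Polarization now gives $\operatorname{avg}_{B(y,20t)}E(b)\le C\eta$, and (1.7) gives the Hessian estimate. ∎
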